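\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmq}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\KS}{KS}

\title{Triality and the Kuga-Satake Correspondence\\ for certain K3 Double Quadrics}
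\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Double quadrics branched in four plane sections form a six-dimensional family of K3 surfaces of Picard number $14$. We prove that their Kuga-Satake correspondence is algebraic, that their Chow motives are of Abelian type, and that all their powers satisfy the Hodge conjecture. The same holds for every projective K3 surface whose rational transcendental lattice embeds in $\qf{1}^2\perp\qf{-1}^6$. The cycles come from the tetragonal construction.
\end{abstract}

\section*{Introduction}

Let $Q\subset\PP^3$ be a smooth quadric in general position with respect to the coordinate tetrahedron. The double cover
\begin{equation}\label{eq:X}
Q(x_1,x_2,x_3,x_4)=0,\qquad y^2=x_1x_2x_3x_4
\end{equation}
has twelve nodes, and its minimal resolution $X_Q$ is a K3 surface. These surfaces have six moduli, and the very general one has rational transcendental lattice
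\[
V=\qf{1}^2\perp\qf{-1}^6 .
\]
If two faces of the tetrahedron become tangent to $Q$, one obtains the double planes branched in six lines. Lombardo, Peters and Sch\"utt \cite{LPS} study these double planes together with the Abelian fourfolds of Weil type attached to them by the Kuga-Satake construction.

For any projective K3 surface $S$, that construction gives an Abelian variety $A$ and an embedding of Hodge structures $\kappa:T(S)\hookrightarrow H^2(A\times A,\Q)$. The Hodge conjecture predicts that $\kappa$ is induced by an algebraic cycle. Paranjape \cite{Par} proved this for the six-line surfaces. His result led to the Hodge conjecture for their squares \cite{Sch} and their powers \cite{Var}, and to the finite-dimensionality of their motives \cite{Lat}. Ingalls, Logan and Patashnick \cite{ILP} treated a second four-dimensional family. Building on work of Markman \cite{Mar} and Voisin \cite{Vo2}, Floccari \cite{Flo} proved that $\kappa$ is algebraic, and that the powers of $S$ satisfy the Hodge conjecture, whenever $T(S)$ embeds in $U^3\perp\qf{-m}$ for some $m>0$. For Chow motives of such surfaces see \cite{FF,Gu}.

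In all these cases $T(S)$ has rank at most $6$, so they lie in the range of the isomorphism $\mathfrak{so}(2,4)\simeq\mathfrak{su}(2,2)$. To our knowledge, the examples of larger rank obtained so far, such as those in \cite{vG,BoL}, have an imaginary quadratic field acting on $T(S)$. A proof for all K3 surfaces was announced in \cite{OAI} and then withdrawn; we make no use of it.

We reach rank $8$, with the full orthogonal group as Hodge group.

\begin{thm*}[=Theorem~\ref{main}]
Let $S$ be a complex projective K3 surface such that $T(S)$ embeds isometrically in $V$, and let $A$ be its Kuga-Satake variety. Then:
\begin{enumerate}
\item the Kuga-Satake correspondence of $S$ is algebraic;
\item the Chow motive of $S$ is of Abelian type, hence finite-dimensional;
\item the Hodge conjecture holds for $S^m\times A^n$, for all $m,n\ge0$.
\end{enumerate}
\end{thm*}

The theorem applies to the surfaces $X_Q$, to every smooth quartic of the form $Q(x_1^2,\dots,x_4^2)=0$, and to infinitely many five-dimensional families of Picard number $15$. It also gives Voisin's conjecture on zero-cycles for all these surfaces (Corollary~\ref{zero}).

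In rank $8$ the relevant feature of the group is triality. The vector representation of $\mathrm{Spin}(8)$ occurs in the product of the two half-spin representations, but in the square of neither. So one should look for a product of two \emph{different} curves. We find them on an Abelian surface.

\begin{thm*}[=Theorem~\ref{dpc}]
Let $(P,\Theta)$ be a principally polarized Abelian surface. Let $\Gamma\subset P$ be a smooth symmetric curve, numerically equivalent to $2\Theta$ and containing no point of order $\le2$. Every finite cover of $P$ that is \'etale outside $\Gamma$ and has ramification indices $\le2$ along $\Gamma$ is dominated by a product of two curves.
\end{thm*}

The two curves cover the curves obtained from $\Gamma$ by Donagi's tetragonal construction \cite{Don}. These are special subvarieties in the sense of \cite{Be1}, and the description of $P$ as the Prym variety of $\Gamma$ is the one used by Verra \cite{Ver}. The point we add is that the difference map of the two tetragonal curves folds exactly over $\Gamma$ (\S\ref{ss:fold}).

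In \S\ref{sec:K3} we pass from such covers to $X_Q$. We use that the two-dimensional representation of the dihedral group of order $8$ is induced both from a cyclic and from a non-cyclic subgroup. The auxiliary surface is a plane section of a symmetric cube, a device borrowed from Drinfeld's construction of automorphic sheaves \cite{Dri}. In \S\ref{sec:KS} we recover $\kappa$ and specialize. The method does not settle the Kuga-Satake problem for a general polarized K3 surface.

\section*{Notation}

We work over $\C$. Chow groups, quadratic spaces and Hodge structures have rational coefficients.
\begin{itemize}
\item $U$ is the hyperbolic plane, $\perp$ denotes an orthogonal sum, and $L(c)$ is $L$ with its form multiplied by $c$.
\item $T(S)\subset H^2(S,\Q)$ is the transcendental part, with the intersection form.
\item $\fh(Y)$ is the Chow motive of $Y$. A motive is \textbf{of Abelian type} if it is a summand of a sum of Tate twists of motives of Abelian varieties.
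\item $\ft(Y)$ is the transcendental motive of a surface $Y$, or of a resolution if $Y$ is singular. For a K3 surface, $\fh(S)$ is the sum of $\ft(S)$ and Tate motives.
\end{itemize}
We use the following results on motives.
\begin{itemize}
\item[(M1)] The motive $\ft(Y)$ is a birational invariant. A dominant rational map of surfaces $Y\dashrightarrow Y'$ makes $\ft(Y')$ a summand of $\ft(Y)$. If a finite group $K$ acts on $Y$, then $\ft(Y/K)=\ft(Y)^K$. For curves, $\ft(C_1\times C_2)$ is a summand of $\fh^1(C_1)\otimes\fh^1(C_2)$. See \cite{KMP}.
\item[(M2)] A motive of Abelian type is finite-dimensional, and its homologically trivial endomorphisms are nilpotent \cite{Kim}.
\item[(M3)] Homological motives of Abelian type form a semisimple Tannakian category, after the usual change of signs \cite{Lie,Jan}.
\item[(M4)] If $S,S'$ are projective K3 surfaces and $T(S)$, $T(S')$ are Hodge isometric, then $\fh(S)\simeq\fh(S')$ and $\ft(S)\simeq\ft(S')$ \cite{Huy}.
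\end{itemize}

\section{A Quadratic Space and Its Spin Group}\label{sec:V}

\subsection{Subspaces}

We have $V\simeq U^2\perp\qf{-1}^4$. By the four squares theorem, $V(c)\simeq V$ for every rational $c>0$. Let
\[
\Omega=\{z\in\PP(V_\C)\mid \qf{z,z}=0,\ \qf{z,\bar z}>0\}
\]
be the period domain. It has dimension $6$, and its two components are exchanged by a rational reflection. Outside a countable union of proper analytic subsets of $\Omega$, the Hodge group is $\SO(V)$.

For each integer $m>0$, the orthogonal complement in $V$ of a vector of square $-m$ has signature $(2,5)$ and determinant $-m$ modulo squares. This gives the five-dimensional families of the introduction. A form of rank at least $4$ represents every non-zero rational number that it represents over $\mathbb R$. Hence every space of signature $(2,n)$ with $n\le3$ embeds in $V$. So does the space $U(2)^2\perp\qf{-2}^2$ of the six-line surfaces.

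\subsection{Clifford Algebras}\label{ss:cl}

We recall the construction from \cite{Del,vG}. Let $L$ be a polarized Hodge structure of K3 type. Its Kuga-Satake variety $\KS(L)$ is defined up to isogeny by
\[
H^1(\KS(L),\Q)=\Cl^+(L),
\]
on which $\GSpin(L)$ acts by left multiplication. The Mumford-Tate group of $\KS(L)$ is the inverse image of the Hodge group of $L$ under $\GSpin(L)\to\SO(L)$.

Fix a non-isotropic $v_0\in L$. The formula $\kappa(v)(x)=vxv_0$ defines an equivariant embedding $L(1)\hookrightarrow\End(\Cl^+(L))$, where $L(1)$ now denotes the Tate twist. A polarization turns it into the \textbf{Kuga-Satake correspondence}
\[
\kappa:L\hookrightarrow H^1\otimes H^1\subset H^2(\KS(L)\times\KS(L),\Q).
\]
If $L=T\perp N$ with $N$ of type $(1,1)$, then $\KS(L)$ is isogenous to a power of $\KS(T)$.

Suppose that $L$ has rank $8$, and let $\Delta^\pm$ be the half-spin representations. Then $\Cl^+(L)_\C\simeq(\Delta^+)^8\oplus(\Delta^-)^8$. The representation $L_\C$ occurs once in $\Delta^+\otimes\Delta^-$, and it occurs neither in $\Delta^+\otimes\Delta^+$ nor in $\Delta^-\otimes\Delta^-$. For $L=V$ one has $\Cl^+(V)\simeq M_4(\mathbb H)^2$, where $\mathbb H=(-1,-1)_\Q$. Thus $\KS(V)\sim A_+^4\times A_-^4$, for two eightfolds $A_\pm$ with quaternionic multiplication. Such eightfolds were studied as Prym varieties in \cite{vGV}.

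\section{The Abelian Varieties Side: Products of Curves}\label{sec:AV}

\begin{thm}\label{dpc}
Let $(P,\Theta)$ be a principally polarized Abelian surface, and $\Gamma\subset P$ a smooth curve with $\Gamma\equiv2\Theta$. Suppose that $\Gamma$ is invariant under $-1$ and contains no fixed point of $-1$. Let $Y\to P$ be a finite surjective map from a normal irreducible surface, \'etale over $P-\Gamma$, with ramification indices $\le2$ along $\Gamma$. Then there are curves $C_1,C_2$ and a dominant rational map $C_1\times C_2\dashrightarrow Y$.
\end{thm}

The proof occupies this section.

\subsection{The Prym Variety}

The curve $\Gamma$ is connected, of genus $5$. The involution $\sigma=-1$ acts freely on it, so the quotient $\pi:\Gamma\to C$ has genus $3$. Put
\[
j:\Gamma\to\Pic^0(\Gamma),\qquad j(x)=\cO(x-\sigma x).
\]
Let $\Pi$ be the identity component of $\ker(1+\sigma)\subset\Pic^0(\Gamma)$, and let $\Pi'$ be the component containing $j(\Gamma)$. Let $s$ be the map which sends a divisor on $\Gamma$ to its sum in $P$.

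\begin{lemma}\label{prym}
There is an isomorphism of varieties $\varphi:\Pi'\to P$ with $2\varphi=s$ and $\varphi(j(x))=x$ for all $x\in\Gamma$.
\end{lemma}

\begin{proof}
Since $\Gamma$ is ample, restriction $\Pic^0(P)\to\Pic^0(\Gamma)$ is injective. Its image is anti-invariant and has dimension $2$, so it is $\Pi$. Identify $P$ with $\Pic^0(P)$ by means of $\Theta$. The composite $P\simeq\Pi\xrightarrow{s}P$ is the endomorphism attached to the pair of cycles $(\Gamma,\Theta)$. It equals $\pm2$, because $\Gamma\equiv2\Theta$ \cite[\S11.6]{BL}. Hence $s|_\Pi=2\varphi_0$ for an isomorphism $\varphi_0:\Pi\to P$.

Choose $x_0\in\Gamma$ and put $\varphi(y)=\varphi_0(y-j(x_0))+x_0$. Since $s(j(x))=2x$, we get $2\varphi=s$. The map $x\mapsto\varphi(j(x))-x$ takes values in $P[2]$ and vanishes at $x_0$, so it is zero.
\end{proof}

\subsection{The Tetragonal Curves}

A basis of $H^0(P,\Omega^1)$ restricts to a basis $\omega_0,\omega_1$ of the anti-invariant forms on $\Gamma$. These two forms have no common zero, since $\Gamma$ is smooth. So $t=\omega_1/\omega_0$ is a map $\Gamma\to\PP^1$ of degree $8$. It factors through a pencil $|M|$ of degree $4$ on $C$. This pencil is complete, because $\pi^*H^0(C,M)$ is the anti-invariant part of $H^0(\Gamma,K_\Gamma)$. Set
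\[
Z=\{D\in\Sym^4\Gamma\mid \pi_*D\in|M|\}.
\]
The map $t:Z\to|M|=\PP^1$ is finite of degree $16$, and
\begin{equation}\label{eq:K}
D+\sigma D\sim K_\Gamma\qquad\text{for }D\in Z.
\end{equation}
A general fibre of $\Gamma\to\PP^1$ has the form $\{\pm p_1,\dots,\pm p_4\}$. The corresponding points of $Z$ are obtained by choosing one point from each pair.

On a component of $Z$, write $\rho=s^*\omega_0$. At $D=p_1+\dots+p_4$ we have
\[
\rho=(r_1+\dots+r_4)\,dt,\qquad r_i=(\omega_0/dt)(p_i)\ne0,\qquad s^*\omega_1=t\rho .
\]
Replacing $p_i$ by $\sigma p_i$ changes the sign of $r_i$.

Choose $\zeta\in\C$ such that no $\zeta r_i$ is purely imaginary. Label the points so that $0<\operatorname{Re}\zeta r_1\le\dots\le\operatorname{Re}\zeta r_4$. Then both $r_1+r_2+r_3+r_4$ and $-r_1+r_2+r_3+r_4$ are non-zero. Let $Z^+$ and $Z^-$ be the normalizations of the components of $Z$ through
\[
D_0=p_1+p_2+p_3+p_4\qquad\text{and}\qquad D_0'=\sigma p_1+p_2+p_3+p_4 .
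\]
The forms $\rho^\pm$ on $Z^\pm$ are non-zero.

A general $D\in Z^\pm$ has $h^0(D)=1$. Indeed, $|D|\subset Z$. If $h^0(D)\ge2$, then $|D|$ would be the unique component of $Z$ through $D$. The map $s$ would be constant on it, which contradicts $\rho^\pm\neq0$.

\subsection{The Difference Map; Proof of Theorem~\ref{dpc}}\label{ss:fold}

By \eqref{eq:K}, the map $(D,D')\mapsto\cO(D-D')$ sends $Z^+\times Z^-$ into $\ker(1+\sigma)$. It sends $(D_0,D'_0)$ to $j(p_1)$, so its image lies in $\Pi'$. Define
\[
\mu:Z^+\times Z^-\to P,\qquad \mu(D,D')=\varphi(\cO(D-D')).
\]
Write $t,t'$ for the maps of the two factors to $\PP^1$. Since $2\mu(D,D')=s(D)-s(D')$, we find
\begin{equation}\label{eq:jac}
4\,\mu^*(\omega_0\wedge\omega_1)=(\rho^+-\rho^-)\wedge(t\rho^+-t'\rho^-)=(t-t')\,\rho^+\wedge\rho^-.
\end{equation}
In particular $\mu$ is dominant.

\begin{lemma}\label{fold}
Every component $R$ of the divisor $\mu^*\Gamma$ which is not a fibre of one of the two projections has multiplicity $2$.
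\end{lemma}

\begin{proof}
Let $(D,D')$ be a general point of $R$. Then $D$ and $D'$ are general on $Z^+$ and $Z^-$, so $h^0(D)=h^0(D')=1$. By Lemma~\ref{prym} there is a point $x\in\Gamma$ with $\mu(D,D')=x$ and
\[
D+\sigma x\sim D'+x .
\]
We claim that $x\in D$. If $h^0(D+\sigma x)=1$, the two divisors are equal, and the claim follows from $x\ne\sigma x$. Otherwise Riemann-Roch and \eqref{eq:K} give
\[
h^0(\sigma D-\sigma x)=h^0(D+\sigma x)-1\ge1 .
\]
Since $h^0(\sigma D)=1$, again $x\in D$.

Write $D=F+x$. Then $D'\sim F+\sigma x$, and therefore $D'=F+\sigma x$. So $t=t'$ on $R$. Also $t(x)=t(D)$ is not constant on $R$, so $R$ dominates $\Gamma$. The multiplicity of $R$ in $\mu^*\Gamma$ is thus one more than the order of the Jacobian of $\mu$ along $R$. At a general point of $R$, the functions $t,t'$ are local coordinates and $\rho^\pm$ do not vanish. By \eqref{eq:jac}, that order is $1$.
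\end{proof}

Remove finitely many points from $Z^\pm$, so as to remove the fibres contained in $\mu^*\Gamma$. Call the resulting curves $Z^\pm_\circ$. By Lemma~\ref{fold}, Abhyankar's lemma and purity of the branch locus, the normalized pull-back of $Y$ is finite \'etale over $Z^+_\circ\times Z^-_\circ$. A subgroup of finite index in $\pi_1(Z^+_\circ)\times\pi_1(Z^-_\circ)$ contains a product of subgroups of finite index. So a component of this pull-back is covered by a product of two curves, and this product dominates $Y$. \qed

\section{The K3 Side: Double Quadrics}\label{sec:K3}

The aim of this section is the following result.

\begin{thm}\label{link}
For a general quadric $Q$ there are curves $C_1,C_2$ such that $\ft(X_Q)$ is a direct summand of $\fh^1(C_1)\otimes\fh^1(C_2)$.
\end{thm}

\subsection{Lattices and Periods}

\begin{lemma}\label{periods}
For a general $Q$, the space $T(X_Q)$ embeds in $V$. The periods of the surfaces $X_Q$, with $Q$ in any dense Zariski open set, contain a non-empty open subset of $\Omega$.
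\end{lemma}

\begin{proof}
The branch curve consists of four conics which meet pairwise in two points. Let $f_1,f_2$ be the pull-backs to $X_Q$ of the rulings of $Q$. Together with the twelve exceptional curves they span
\[
U(2)\perp\qf{-2}^{12}\simeq U\perp\qf{-1}^{12}.
\]
The rational K3 lattice is $U^3\perp\qf{-1}^{16}$. By Witt cancellation, the orthogonal complement of these classes is $V$.

Quadrics modulo the diagonal torus depend on $9-3=6$ parameters. The configuration can be recovered from $(X_Q,f_1,f_2)$, so a given K3 surface arises from at most countably many configurations. By the local Torelli theorem, the period map to the six-dimensional domain $\Omega$ has discrete fibres. Hence its image has non-empty interior.
\end{proof}

\subsection{Binary Cubics}

We identify $\Sym^3\PP^1$ with the projective space of binary cubics. Consider the following data:
\begin{itemize}
\item a map $\psi:\PP^1_w\to\PP^1_z$ of degree $2$;
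\item four points $w_1,\dots,w_4\in\PP^1_w$;
\item a plane $\Lambda\subset\Sym^3\PP^1_z$.
\end{itemize}
The map $\Sym^3\psi$ is given by quadratic forms, so the inverse image of $\Lambda$ is a quadric $Q_\Lambda\subset\Sym^3\PP^1_w$. The planes $\{f\mid f(w_k)=0\}$ form a tetrahedron. Put $g(w)=\prod_k(w-w_k)$.

\begin{lemma}\label{dominant}
A general pair consisting of a quadric and a tetrahedron arises, up to projective equivalence, from general data $(\psi,w_k,\Lambda)$.
\end{lemma}

\begin{proof}
The data form an irreducible variety, so it suffices to find a dominant subfamily. Take
\[
\psi(w)=\frac{(w-a)(w-a')}{(w-b)(w-b')},
\]
and let $\Lambda$ be defined by a linear combination of the evaluations at $z=0$ and $z=\infty$. Then $Q_\Lambda$ is defined by a linear combination of $f(a)f(a')$ and $f(b)f(b')$.

Choose constants $\tau_k\ne0$ and coordinates $x_k$ with $\tau_kx_k=f(w_k)/g'(w_k)$. Lagrange interpolation gives
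\[
\frac{f(u)}{g(u)}=\ell_u(x):=\sum_k\frac{\tau_kx_k}{u-w_k}.
\]
We must show that the forms
\[
q=\ell_a\ell_{a'}+c\,\ell_b\ell_{b'}
\]
are dense in the ten-dimensional space of quadratic forms.

As $\tau_k$ and $w_k$ vary, $(\ell_a,\ell_{a'})$ is a general pair of linear forms. So at $c=0$ the derivatives of $q$ in these parameters span the seven-dimensional space of quadratic forms vanishing on the line $\ell_a=\ell_{a'}=0$. This line consists of the cubics $(w-a)(w-a')m(w)$ with $m$ linear. On it, $\ell_b\ell_{b'}$ is a non-zero multiple of $m(b)m(b')$. For $b\ne b'$, this form and its derivatives in $b$ and $b'$ span all three dimensions of quadratic forms in $m$. Hence a maximal minor of the Jacobian of $q$ has the form $c^2(\epsilon+O(c))$ with $\epsilon\ne0$.
\end{proof}

From now on the data are general, and $X$ denotes the K3 surface birational to the double cover $y^2=\prod_kf(w_k)$ of $Q_\Lambda$.

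\subsection{A Dihedral Cover}

Let $w\mapsto w'$ be the covering involution of $\psi$. Let $W$ be the smooth curve with function field $\C(w,v,v')$, where
\[
v^2=g(w),\qquad v'^2=g(w').
\]
It is a Galois cover of $\PP^1_z$ whose group $\mathsf D$ is dihedral of order $8$. This group acts on $E=\Q v\oplus\Q v'$ by signed permutations, and $E$ is absolutely irreducible. We consider two subgroups of index $2$:
\begin{itemize}
\item the cyclic group $\mathsf D_1$ generated by $(w,v,v')\mapsto(w',v',-v)$;
\item the group $\mathsf D_2$ of sign changes $(w,v,v')\mapsto(w,\pm v,\pm v')$.
\end{itemize}
We have $W/\mathsf D_2=\PP^1_w$.

The cover $W\to\PP^1_z$ is branched at the four points $\psi(w_k)$ and at the two branch points of $\psi$. Over $\psi(w_k)$, an inertia group changes the sign of just one of $v,v'$. Over a branch point of $\psi$, it is generated by an involution outside $\mathsf D_2$. No inertia group meets $\mathsf D_1$ non-trivially. So $\Sigma=W/\mathsf D_1$ is a curve of genus $2$ with hyperelliptic map $\Sigma\to\PP^1_z$, and $W\to\Sigma$ is \'etale.

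Let $\widehat Y\subset W^3$ be the inverse image of $\Lambda$ under the finite map $W^3\to\Sym^3\PP^1_z$. By Bertini's theorem it is a smooth connected surface. It carries an action of
\[
G=\mathsf D^3\rtimes\mathfrak S_3,\qquad\text{with subgroups}\qquad K_i=\mathsf D_i^3\rtimes\mathfrak S_3\quad(i=1,2).
\]
The quotient $\widehat Y/K_2$ is $Q_\Lambda$. The quotient $Y=\widehat Y/K_1$ is the inverse image of $\Lambda$ in $\Sym^3\Sigma$, and it is also smooth by Bertini's theorem.

Choose a $\mathsf D_i$-eigenvector in $E_\C$, taking $v$ when $i=2$. Its third tensor power spans a line in $E_\C^{\otimes3}$ on which $K_i$ acts by a character $\chi_i$. Here $\mathfrak S_3$ acts by permuting the factors. The representation $E^{\otimes 3}$ of $G$ is absolutely irreducible, of dimension $8=[G:K_i]$. Therefore
\begin{equation}\label{eq:ind}
\operatorname{Ind}_{K_1}^G\chi_1\simeq E_\C^{\otimes3}\simeq\operatorname{Ind}_{K_2}^G\chi_2 .
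\end{equation}
Put $Y'=\widehat Y/\ker\chi_1$.

\begin{lemma}\label{summand}
The map $Y'\to Y$ is \'etale, and $\ft(X)$ is a direct summand of $\ft(Y')$.
\end{lemma}

\begin{proof}
Suppose that an element of $K_1$ fixes a point of $W^3$. Since $\mathsf D_1$ acts freely on $W$, the product of its entries along each cycle of the underlying permutation is $1$. So the element lies in $\ker\chi_1$. This proves the first assertion.

Write a point of $\widehat Y$ as a triple $(u_i,v_i,v'_i)_{i=1,2,3}$, and put $f=\prod_i(w-u_i)$. The function $y=v_1v_2v_3$ transforms under $K_2$ by $\chi_2$, and
\[
y^2=\prod_ig(u_i)=\prod_kf(w_k).
\]
So $X$ is birational to $\widehat Y/\ker\chi_2$.

Let $e\in\Q[K_2]$ be the idempotent of the quadratic character $\chi_2$. Let $e'$ be the averaging idempotent of $\ker\chi_1$. Since $\ft(Q_\Lambda)=0$, (M1) gives
\[
\ft(X)=e\,\ft(\widehat Y),\qquad \ft(Y')=e'\,\ft(\widehat Y).
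\]
By \eqref{eq:ind}, the module $\Q[G]e\simeq E^{\otimes3}$ is a summand of $\Q[G]e'$. Hence $e=ab$ for some $a\in e\,\Q[G]e'$ and $b\in e'\Q[G]e$. These elements exhibit $\ft(X)$ as a summand of $\ft(Y')$.
\end{proof}

\subsection{The Branch Curve; Proof of Theorem~\ref{link}}

Let $\iota$ be the hyperelliptic involution of $\Sigma$, and put $P=\Pic^3(\Sigma)$. We choose one of the $16$ fixed points of $\iota^*$ as origin, so that $\iota^*=-1$.

\begin{lemma}\label{branch}
The map $Y\to P$ is a finite double cover. Its branch curve $\Gamma$ satisfies the hypotheses of Theorem~\ref{dpc}.
\end{lemma}

\begin{proof}
The map $\Sym^3\Sigma\to P$ is a $\PP^1$-bundle with fibres $|L|$. On such a fibre, the finite map to $\Sym^3\PP^1_z$ sends a section to its product with its $\iota$-conjugate. So it is given by quadratic forms.

Suppose that two distinct divisors in $|L|$ have the same image. They can be written as $F+H$ and $F+\iota H$, with $H\sim\iota H$ and $H\ne\iota H$. This is impossible if $\deg H=1$. If $\deg H=2$, it forces $H\in|K_\Sigma|$, and then $H=\iota H$. So $\deg H=3$ and $L\simeq\iota^*L$.

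For all but $16$ bundles $L$, the image of $|L|$ is therefore a smooth conic, and it lies in a unique plane. Each of the remaining images lies in at most a pencil of planes. So the planes containing the image of some fibre form a family of dimension at most $2$, and the general plane $\Lambda$ is not among them. Thus $Y\to P$ is finite of degree $2$.

The curve $\Gamma$ is smooth because $Y$ is smooth, and it is symmetric because $Y$ is $\iota$-invariant. A general $\Lambda$ cuts each of the $16$ special fibres in two distinct points, so $\Gamma$ avoids the fixed points.

Finally, $\Sym^3\Sigma$ is the bundle of lines in a vector bundle $\mathcal E$ of rank $2$ with $c_1(\mathcal E)\equiv-\Theta$. Its tautological class $\xi$ is the class of $p+\Sym^2\Sigma$ \cite[VII.2]{ACGH}. We have $Y\equiv2\xi$. So $Y$ is defined by a quadratic form on $\mathcal E$ with values in a numerically trivial line bundle, and the discriminant of this form has class $-2c_1(\mathcal E)\equiv2\Theta$.
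\end{proof}

By Lemmas~\ref{summand} and~\ref{branch}, the cover $Y'\to P$ satisfies the hypotheses of Theorem~\ref{dpc}. So $Y'$ is dominated by a product $C_1\times C_2$. By (M1) and Lemma~\ref{summand}, $\ft(X)$ is a summand of $\fh^1(C_1)\otimes\fh^1(C_2)$. Lemma~\ref{dominant} completes the proof of Theorem~\ref{link}. \qed

\section{The Kuga-Satake Construction}\label{sec:KS}

\begin{thm}\label{main}
Let $S$ be a projective K3 surface such that $T(S)$ embeds isometrically in $V$, and let $A=\KS(T(S))$. Then the Kuga-Satake correspondence of $S$ is algebraic, $\fh(S)$ is of Abelian type, and the Hodge conjecture holds for all $S^m\times A^n$.
\end{thm}

We first treat a very general period, then specialize, and finally determine all Hodge classes.

\subsection{From Two Curves to the Kuga-Satake Variety}

\begin{prop}\label{generic}
Let $S$ be a projective K3 surface such that $T=T(S)$ has rank $8$ and Hodge group $\SO(T)$. Suppose that $\ft(S)$ is a summand of $\fh^1(C_1)\otimes\fh^1(C_2)$, and put $A=\KS(T)$. Then there are morphisms of Chow motives
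\[
\alpha:\ft(S)\to\fh^2(A\times A),\qquad\beta:\fh^2(A\times A)\to\ft(S)
\]
such that $\alpha$ induces $\kappa$ and $\beta\alpha=\mathrm{id}$.
\end{prop}

\begin{proof}
Put $B=J(C_1)\times J(C_2)$ and $H=H^1(B,\Q)$. By hypothesis there is an algebraic embedding $T\hookrightarrow H\otimes H$.

Let $\fg$ be the Lie algebra of the Hodge group of $A\times B$. It is reductive and maps onto $\fs=\mathfrak{so}(T)$, so $\fg=\fs\oplus\fg'$. Let $u=u_1+u'\in\fg_\C$ be the element which acts by $\pm\frac12$ on the two Hodge summands of $H^1(A\times B,\C)$. Then $u_1$ acts on $T_\C$ with eigenvalues $1,0,-1$, of multiplicities $1,6,1$.

Write $H=H_0\oplus H_1$ with $H_0=H^{\fs}$ and $H_1=\fs H$. Let $F\otimes F'$ be an irreducible constituent of $H_{1,\C}$, where $F$ is an $\fs$-module of highest weight $(\lambda_1,\dots,\lambda_4)\ne0$. The extreme eigenvalues of $u_1$ on $F$ are $\pm\lambda_1$, while $u$ has only the eigenvalues $\pm\frac12$. Hence $\lambda_1=\frac12$, so $F=\Delta^\pm$, and $u'$ acts as zero on $F'$.

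It follows that the complexification of the rational ideal
\[
\fs\oplus\ker(\fg'\to\End H_1)
\]
contains $u$. By minimality of the Hodge group, this ideal is $\fg$. So $\fg'$ acts trivially on $H_1$, and $H_{1,\C}$ is a sum of copies of $\Delta^\pm$ as a $\fg$-module.

Every $\fg$-linear map between the complex first cohomology groups of $A$ and $B$ is a complex combination of maps induced by homomorphisms. So it is algebraic with complex coefficients. The $\fs$-module $T_\C$ does not occur in $H_0\otimes H$, in $H\otimes H_0$, or in the square of a half-spin module. Projecting the embedding $T\hookrightarrow H\otimes H$ to suitable constituents, and exchanging the factors if necessary, we obtain a non-zero algebraic map
\[
T_\C\to\Delta^+\otimes\Delta^- .
\]
Such an equivariant map is unique up to a scalar. Its composites with the embeddings $\Delta^\pm\hookrightarrow H^1(A,\C)$ and with the exchange of factors span all $\fg$-maps $T_\C\to H^1(A,\C)^{\otimes2}$. So $\kappa$ is a complex combination of algebraic classes. Being rational, it is a rational combination of them. This gives $\alpha$.

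By (M3), $\alpha$ has a left inverse $\beta$ modulo homological equivalence. By (M2), $\beta\alpha$ is invertible. Replace $\beta$ by $(\beta\alpha)^{-1}\beta$.
\end{proof}

\subsection{Specialization}\label{ss:spec}

The even lattice $L=(U^2\perp\qf{-2}^4)(4)$ is isometric to $V$ over $\Q$ and contains no vector of square $-2$. It has rank $8$, so it embeds primitively in the K3 lattice \cite[\S1.12]{Nik}. Let $M$ be its orthogonal complement.

Let $S$ be as in Theorem~\ref{main}. An embedding $T(S)\subset L_\Q$ defines a point of $\Omega$. By surjectivity of the period map, this is the period of a marked K3 surface $S_0$. The surface $S_0$ is projective, and $T(S_0)$ is Hodge isometric to $T(S)$. By (M4), we may replace $S$ by $S_0$.

\begin{prop}\label{special}
The motive $\fh(S_0)$ is of Abelian type. The Kuga-Satake correspondence of the Hodge substructure $L_\Q\subset H^2(S_0,\Q)$ is algebraic.
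\end{prop}

\begin{proof}
No $(-2)$-class of $S_0$ is orthogonal to $M$, because $L$ contains no such class. The walls of these classes are locally finite in the positive cone. So some $h\in M$ with $h^2>0$ lies on no wall. After changing the marking by a sign and an element of the Weyl group, $h$ is ample.

The moduli theory of lattice polarized K3 surfaces with level structure now gives a smooth projective family $\mathcal S\to B$ containing $S_0$. Here $B$ is smooth and irreducible, the classes in $M$ are constant and algebraic, and the period map is dominant onto an arithmetic quotient of a component of $\Omega$. After a finite \'etale base change, the varieties $A_b=\KS(L_b)$ form an Abelian scheme, and $\kappa_b$ is a flat section \cite{Del}.

Let $(d_i)$ and $(d_i^*)$ be dual bases of $M_\Q$, and put $o=c_2(\mathcal S_b)/24$. The correspondences
\[
p_b=\Delta_{\mathcal S_b}-o\times\mathcal S_b-\mathcal S_b\times o-\sum_i d_i\times d_i^*
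\]
are projectors which come from a relative cycle. The motive $(\mathcal S_b,p_b)$ has cohomology $L_b$, and its complement in $\fh(\mathcal S_b)$ is a sum of Tate motives.

Let $B'\subset B$ be the set of points $b$ for which there are morphisms
\[
(\mathcal S_b,p_b)\xrightarrow{\alpha}\fh^2(A_b\times A_b)\xrightarrow{\beta}(\mathcal S_b,p_b)
\]
such that $\alpha$ induces $\kappa_b$ and $\beta\alpha=p_b$. This set is a countable union of closed subvarieties. Indeed, the cycles and the rational equivalences involved are parametrized by countably many varieties over $B$, and both conditions are preserved by specialization of cycles in smooth projective families; compare \cite[Ch.~3]{Vo3}.

By Lemma~\ref{periods}, there is a non-empty analytic open subset of $B$ whose very general point $b$ has the following two properties. The Hodge group of $L_b$ is $\SO(L_b)$, and $L_b=T(\mathcal S_b)$ is Hodge isometric to $T(X_Q)$ for a quadric $Q$ to which Theorem~\ref{link} applies. By (M4) and Proposition~\ref{generic}, such a point lies in $B'$. Baire's theorem gives $B'=B$. In particular $B'$ contains the point corresponding to $S_0$.
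\end{proof}

\subsection{Hodge Classes; Proof of Theorem~\ref{main}}

We keep the surface $S_0$, and now write $L$ for the rational Hodge structure $L_\Q=T\perp N$, where $T=T(S_0)$. Put $A_L=\KS(L)$.

By (M3), the homological motive $\fh^1(A_L)$ generates a semisimple Tannakian category. By Proposition~\ref{special}, this category contains the motive of $S_0$. Let $\mathcal G\subset\mathrm{GL}(\Cl^+(L))$ be its Tannaka group. The $\mathcal G$-invariant tensors are exactly the algebraic ones, and $\mathcal G$ contains the Mumford-Tate group $\MT$ of $A_L$. We show that $\mathcal G=\MT$. For related arguments see \cite{Sch,Var}.

Hodge endomorphisms of $H^1(A_L,\Q)$ are algebraic. So $\mathcal G$ commutes with every complex endomorphism that commutes with $\MT$. In particular it commutes with right multiplication by $\Cl^+(L)$, so it acts by left multiplications. By Proposition~\ref{special} it also normalizes $\kappa(L)$. Hence
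\[
\mathcal G\subset\GSpin(L).
\]

Let $\omega\in\Cl(L)_\C$ be an even or odd element fixed by $\MT$ under conjugation. Then $x\mapsto\omega x$, respectively $x\mapsto\omega xv_0$, is an endomorphism of $\Cl^+(L)_\C$ commuting with $\MT$. So $\mathcal G$ fixes $\omega$. Since $\Cl(L)\simeq\bigwedge^*L$ equivariantly, we conclude:
\begin{equation}\label{eq:fix}
\mathcal G\text{ fixes every element of }\textstyle\bigwedge^*L_\C\text{ that is fixed by }\MT.
\end{equation}
In particular $\mathcal G$ fixes $N$ pointwise. Let $\overline{\mathcal G}$ be its image in $\SO(T)$.

By Zarhin's theorem \cite{Zar}, the algebra $F$ of Hodge endomorphisms of $T$ is a totally real field or a CM field. The Hodge group of $T$ is the identity component of the centralizer of $F$ in $\SO(T)$. There are two cases.
\begin{itemize}
\item Suppose that $F$ is a CM field. Its purely imaginary elements lie in $\mathfrak{so}(T)=\bigwedge^2T$, and they generate $F$. By \eqref{eq:fix}, $\overline{\mathcal G}$ centralizes $F$. This centralizer is a unitary group, hence connected.
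\item Suppose that $F$ is totally real. Write $T_\C=\bigoplus_\nu T_\nu$, where $\nu$ runs through the embeddings of $F$. The complexified Hodge group is $\prod_\nu\SO(T_\nu)$, and it fixes a volume element of each $T_\nu$. By \eqref{eq:fix}, so does $\overline{\mathcal G}$. Hence $\overline{\mathcal G}$ preserves each $T_\nu$ and has determinant $1$ on it.
\end{itemize}
In both cases $\overline{\mathcal G}$ lies in the Hodge group of $T$. The inverse image of that group in $\GSpin(L)$ is $\MT$, by \S\ref{ss:cl}. Therefore $\mathcal G=\MT$.

It follows that all Hodge classes on $S_0^m\times A_L^n$ are algebraic. We have $\fh(S)\simeq\fh(S_0)$, and $A_L$ is isogenous to a power of $A$. So the Hodge conjecture holds for $S^m\times A^n$. In particular the Kuga-Satake correspondence of $S$, which is a Hodge class on $S\times A\times A$, is algebraic. Finally, $\fh(S)$ is of Abelian type by Proposition~\ref{special}. \qed

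\subsection{Quartics and Zero-Cycles}

\begin{corr}
The conclusions of Theorem~\ref{main} hold for every smooth quartic surface $S$ with equation $Q(x_1^2,x_2^2,x_3^2,x_4^2)=0$.
\end{corr}

\begin{proof}
Smoothness of $S$ means that $Q$ is smooth, is transverse to the faces and edges of the tetrahedron, and avoids its vertices. So the first part of the proof of Lemma~\ref{periods} applies, and $T(X_Q)$ embeds in $V$. The functions $x_k^2$ and $x_1x_2x_3x_4$ define a rational map $S\dashrightarrow X_Q$ of degree $4$. Hence $T(S)$ is isometric to $T(X_Q)$ with its form multiplied by $4$, and this embeds in $V$.
\end{proof}

The second assertion below was conjectured for all K3 surfaces by Voisin \cite{Vo1}.

\begin{corr}\label{zero}
Let $S$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item A correspondence in $\CH^2(S\times S)$ which acts as zero on $H^{2,0}(S)$ acts nilpotently on zero-cycles of degree zero.
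\item If $z,z'\in\CH_0(S)$ have degree zero, then $z\times z'=z'\times z$ in $\CH_0(S\times S)$.
\end{enumerate}
\end{corr}

\begin{proof}
The group of zero-cycles of degree zero is $\CH^2(\ft(S))$. Since $T(S)$ is an irreducible Hodge structure, a correspondence as in (1) induces a homologically trivial endomorphism of $\ft(S)$. Now apply (M2).

For (2), note that $z\times z'-z'\times z$ lies in $\CH^4(\bigwedge^2\ft(S))$. The inclusion $\mathfrak{so}(T(S))\subset\End H^1(A,\Q)$ makes $\bigwedge^2T(S)$ a Hodge summand of $H^2(A\times A,\Q)(-1)$. By Theorem~\ref{main} and (M2), $\bigwedge^2\ft(S)$ is then a summand of $\fh^2(A\times A)(-1)$. So the cycle lies in a summand of $\CH^3(\fh^2(A\times A))$. This is the piece $\CH^3_{(4)}$ of Beauville's decomposition, and it vanishes because $\CH^p_{(s)}=0$ for $s>p$ \cite{Be2}.
\end{proof}

\begin{rmq}
We have shown that $Y'$ is dominated by a product of curves. For $X_Q$ itself we obtain only a correspondence with such a product, and we do not know whether $X_Q$ is dominated by one. The next natural case is that of the quartics $Q(x_1^2,\dots,x_4^2)+c\,x_1x_2x_3x_4=0$. They have seven moduli and transcendental rank $9$, where triality is no longer available.
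\end{rmq}

\end{document}
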